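\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Disk}{\mathbb D}
\newcommand{\Circ}{\mathbb S}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Nn}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}

\title[P\'olya's inequalities via Maslov index]{P\'olya's inequalities for
simply connected planar domains via Maslov index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove P\'olya's conjecture, for both the Dirichlet and the Neumann Laplacian, on every
simply connected planar domain of finite area. The proof compares eigenvalue counting
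functions in a constant magnetic field with Maslov indices of paths defined along the
boundary, and it also gives sharp magnetic versions of the two inequalities.
\end{abstract}

\maketitle

\section{Introduction}

P\'olya's conjecture (see \cite{Pol}) states that the leading term of Weyl's law bounds the
Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\dots$ of a Euclidean domain $\Omega$ from
below, and its Neumann eigenvalues $0=\nu_1\le\nu_2\le\dots$ from above. In the plane it
reads:
\begin{equation}\label{eq:polya}
\nu_{k+1}(\Omega)\le\frac{4\pi k}{|\Omega|}\le\lambda_k(\Omega),\qquad k\ge1.
\end{equation}
The classical proof requires that $\Omega$ tile the plane (see \cite{Kel,Pol}). For a general
domain, Fourier analysis gives \eqref{eq:polya} up to a factor $2$ on each side (see
\cite{Ber,Kro,LY}), and isoperimetric inequalities give it for $k=1,2$ (see \cite{BH,GNP} and
the references there). Filonov, Levitin, Polterovich and Sher used estimates for Bessel
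functions to settle the disk and circular sectors \cite{FLPS1}, and the Dirichlet problem on
annuli \cite{FLPS2}. There are also an improved Neumann constant for convex domains
\cite{Fil}, a Dirichlet bound with an $\varepsilon$-loss above an explicit threshold
\cite{JL}, and results for Cartesian products \cite{HW,Lap}. We know of no earlier proof of
either inequality in \eqref{eq:polya} for all convex domains.

The area plays a more rigid role in the presence of a constant magnetic field $B$, because the
flux $B|\Omega|/2\pi$ is an index, up to a boundary term (see \cite{AC,APS}). Fournais, Frank,
Goffeng, Kachmar and Persson Sundqvist \cite{FFGKP} used this fact, through a Dirac operator on
the boundary, to bound from below the number of Neumann eigenvalues under the first Landau
level. Their argument is the closest to ours, and the case $n=1$ of
Proposition~\ref{thm:neumann} is due to them. To reach \eqref{eq:polya} one must let $B$ tend to
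zero, and so control arbitrarily many Landau levels at once. For tiling domains, Dirichlet bounds of this kind
were obtained by Frank, Loss and Weidl \cite{FLW}.

Our starting point is an idea of Javaloyes and Piccione \cite{JP}, which develops work of
Lytchak \cite{Lyt}: two counts can be compared by writing them as Maslov indices of one path
relative to two Lagrangians, since the change of reference costs at most the dimension $n$ of a
Lagrangian. We attach to $\partial\Omega$ two paths of unitary $n\times n$ matrices, where $n$ is
the number of Landau levels. Their Maslov indices relative to the diagonal control the Dirichlet
and the Neumann counting functions. Averaged over a circle of reference Lagrangians, each index
equals $n$ times the flux. The cost of the change of reference has the favorable sign in the
Neumann case, and in the Dirichlet case it is absorbed exactly by the $n$ constant functions. In
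this way we prove that \emph{both inequalities \eqref{eq:polya} hold for every simply connected
planar domain of finite area}, with no assumption on the boundary (Theorem~\ref{thm:main}).
The conjecture for domains with holes, and for general domains in higher dimension, is not
settled here.

Section~\ref{sec:prelim} fixes the notation for eigenvalues, and recalls the index theorem for
Toeplitz operators and the Maslov index of a unitary path. These two are combined in
Section~\ref{sec:estimate}. There we obtain the estimate \eqref{eq:estimate}, and we relate the
Maslov index of a periodic first order system to the sign of its quadratic form
(Proposition~\ref{thm:index}).

The eigenvalue bounds occupy Section~\ref{sec:comparison}. In Subsection~\ref{sub:paths} we
construct a connection of rank $n$ whose curvature \eqref{eq:curvature} has rank one, and we
derive a Green identity for it. Subsection~\ref{sub:results} contains the magnetic inequalities
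(Propositions~\ref{thm:dirichlet} and \ref{thm:neumann}), the proof of \eqref{eq:polya}, and a
consequence in every dimension. Section~\ref{sec:final} comments on sharpness and on the cases
that remain.

\section{Preliminaries}\label{sec:prelim}

\subsection{Eigenvalues and counting functions}
We identify $\R^2$ with $\C$ by $z=x+iy$, and write
$\partial=\frac12(\partial_x-i\partial_y)$, $\bar\partial=\frac12(\partial_x+i\partial_y)$.
Functions are complex valued, Hermitian products are linear in the first variable, and
$\|\cdot\|$ is the norm of $L^2(\Omega)$. A \emph{domain} is a nonempty connected open set. It is
\emph{smooth} if it is bounded and its boundary is of class $C^\infty$.

For a domain $\Omega$ of finite area, set:
\[
\lambda_k(\Omega)=\inf_{\substack{\Nn\subset C^\infty_c(\Omega)\\ \dim\Nn=k}}\
\max_{u\in\Nn\setminus\{0\}}\frac{\|\nabla u\|^2}{\|u\|^2},\qquad
\nu_k(\Omega)=\inf_{\substack{\Nn\subset H^1(\Omega)\\ \dim\Nn=k}}\
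\max_{u\in\Nn\setminus\{0\}}\frac{\|\nabla u\|^2}{\|u\|^2}.
\]
The $\lambda_k$ are the Dirichlet eigenvalues. The $\nu_k$ are the Neumann eigenvalues whenever the
Neumann spectrum is discrete, for instance when $\Omega$ is bounded and Lipschitz. We will not need
discreteness.

For $B\ge0$, the magnetic gradient is $\nabla_B=\nabla-\frac{iB}2(-y,x)$. In terms of the operators
\[
\partial_B=\partial-\tfrac B4\bar z,\qquad \bar\partial_B=\bar\partial+\tfrac B4z,
\]
the formal adjoint of $\partial_B$ is $-\bar\partial_B$, and:
\begin{equation}\label{eq:scalar}
[\partial_B,\bar\partial_B]=\tfrac B2,\qquad
|\nabla_Bu|^2=2|\partial_Bu|^2+2|\bar\partial_Bu|^2,\qquad
|\nabla_Bu-\nabla u|=\tfrac B2|z|\,|u|.
\end{equation}
Let $N^D_B(\lambda)$ be the supremum of the dimensions of the subspaces of $C_c^\infty(\Omega)$
whose nonzero elements satisfy $\|\nabla_Bu\|^2<\lambda\|u\|^2$. For bounded $\Omega$, define
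$N^N_B(\lambda)$ in the same way using $H^1(\Omega)$. These are the numbers of Dirichlet and
Neumann eigenvalues of $\nabla_B^*\nabla_B$ strictly below $\lambda$. On the whole plane, for $B>0$,
the spectrum consists of the \emph{Landau levels} $B,3B,5B,\dots$

If $\Omega$ is simply connected and has finite area, there is a conformal map $f$ from the unit disk
$\Disk$ onto $\Omega$. The sets
\begin{equation}\label{eq:exhaustion}
\Omega_r=f(r\Disk),\qquad 0<r<1,
\end{equation}
are smooth simply connected domains which exhaust $\Omega$. If $\Omega$ itself is smooth, then $f$
extends to a $C^\infty$ diffeomorphism of the closures (see \cite[Chapter~3]{Pom}).

\subsection{Toeplitz operators}
Let $\Circ=\R/2\pi\Z$. We split $L^2(\Circ,\C^n)=\Hh_+\oplus\Hh_-$, where the Fourier series
$\sum_m\psi_me^{imt}$ runs over $m\ge0$ for $\Hh_+$ and over $m<0$ for $\Hh_-$. The corresponding
orthogonal projections $P_\pm$ preserve smoothness. We denote by $\Hh_-\oplus\C^n$ the space of
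series over $m\le0$.

Let $\Phi:\Circ\to\mathrm{GL}(n,\C)$ be smooth, and let $\wind\Phi$ be the winding number of
$\det\Phi$. We will use two facts:
\begin{itemize}
\item[(T1)] $P_+\Phi P_-$ and $P_-\Phi P_+$ map $L^2$ into $C^\infty$;
\item[(T2)] $P_\pm\Phi:\Hh_\pm\to\Hh_\pm$ is a Fredholm operator of index $\mp\wind\Phi$.
\end{itemize}
The first follows from the rapid decay of the Fourier coefficients of $\Phi$. The second, for
$\Hh_+$, is the theorem of Gohberg and Krein (see \cite{BS}). The case of $\Hh_-$ follows from it,
because multiplication by $\Phi$ is invertible on $L^2$ and is block diagonal modulo compact
operators.

\subsection{Maslov index}
Give $\C^n\oplus\C^n$ the skew-Hermitian form
$\omega\big((p,q),(p',q')\big)=i\langle p,p'\rangle-i\langle q,q'\rangle$. Its Lagrangian subspaces
are the graphs of the unitary matrices, so a path in $\mathrm U(n)$ is the same thing as a
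Lagrangian path. For $\phi\in\R$, let $L_\phi$ be the graph of $e^{2\pi i\phi}I$; thus $L_0$ is the
diagonal. For $X\in\mathrm U(n)$, let $R_\phi(X)$ be the unique Hermitian matrix with spectrum in
$\left]\phi-1,\phi\right]$ such that $X=e^{2\pi iR_\phi(X)}$.

Given a continuous path $U:[a,b]\to\mathrm U(n)$, let $w(U)$ be the increment along $[a,b]$ of a
continuous determination of $\frac1{2\pi}\arg\det U$. The \emph{Maslov index} of $U$ relative to
$L_\phi$ is the integer:
\begin{equation}\label{eq:maslov}
\mu_\phi(U)=w(U)-\tr R_\phi\big(U(b)\big)+\tr R_\phi\big(U(a)\big).
\end{equation}
It is the net number of eigenvalues of $U$ that pass counterclockwise through $e^{2\pi i\phi}$. As
in \cite{JP}, a positive crossing is counted at the initial instant but not at the final one. Only
formula \eqref{eq:maslov} will be used below.

\section{An estimate on the Maslov index of a periodic system}\label{sec:estimate}

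In a real symplectic space of dimension $2n$, the Maslov indices of a path relative to two
Lagrangians differ by at most $n$ (see \cite[Proposition~3.3]{JP}). We need the unitary version of
this fact for a path that starts at one of the two Lagrangians. In that case the difference has a
sign, and the proof is immediate.

\begin{lem}\label{thm:difference}
Let $U:[a,b]\to\mathrm U(n)$ be continuous, with $U(a)=I$, and let $r_1,\dots,r_n$ be the eigenvalues
of $R_0\big(U(b)\big)$. For all $\phi\in\left[0,1\right[$:
\[
\mu_0(U)-\mu_\phi(U)=\#\{j: r_j\le\phi-1\}\in\{0,\dots,n\}.
\]
\end{lem}
\begin{proof}
We have $R_\phi(I)=R_0(I)=0$. The eigenvalues of $R_\phi\big(U(b)\big)$ are obtained from the $r_j$ by
adding $1$ to those that are at most $\phi-1$. Now use \eqref{eq:maslov}.
\end{proof}

\begin{cor}\label{thm:average}
Under the same assumptions, $\int_0^1\mu_\phi(U)\dd\phi=w(U)$, and $w(U)\le\mu_0(U)<w(U)+n$.
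\end{cor}
\begin{proof}
Integrating in Lemma~\ref{thm:difference} gives
$\int_0^1(\mu_0-\mu_\phi)\dd\phi=-\sum_jr_j=\mu_0-w$. The integrand lies between $0$ and $n$, and it
vanishes for $\phi$ close to $0$.
\end{proof}

Let now $H$ be a smooth function on $\Circ$ with values in the Hermitian $n\times n$ matrices. Let
$U:\R\to\mathrm U(n)$ solve $U'=iHU$, $U(0)=I$, and set $\mu(H)=\mu_0\big(U\vert_{[0,2\pi]}\big)$.
Since $\det U(t)=\exp\big(i\int_0^t\tr H\big)$, Corollary~\ref{thm:average} gives:
\begin{equation}\label{eq:estimate}
\mu(H)-n<\frac1{2\pi}\int_0^{2\pi}\tr H\dd t\le\mu(H).
\end{equation}
The quadratic form of the system is the real valued function:
\[
Q_H(\varphi)=\int_0^{2\pi}\langle-i\varphi'-H\varphi,\varphi\rangle\dd t,\qquad
\varphi\in C^\infty(\Circ,\C^n).
\]

\begin{lem}\label{thm:floquet}
There is a smooth loop $g:\Circ\to\mathrm U(n)$ with $\wind g=\mu(H)$ such that, for smooth $\psi$:
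\[
Q_H(g\psi)\ge0\quad\text{if }\psi\in\Hh_+,\qquad
Q_H(g\psi)<0\quad\text{if }\psi\in\Hh_-\setminus\{0\}.
\]
\end{lem}
\begin{proof}
Set $R=R_0\big(U(2\pi)\big)$ and $g(t)=U(t)e^{-itR}$. From $U(t+2\pi)=U(t)e^{2\pi iR}$ we see that $g$
is $2\pi$-periodic, and \eqref{eq:maslov} gives $\wind g=\mu(H)$. Since $-ig'=Hg-gR$, we have:
\[
Q_H(g\psi)=\int_0^{2\pi}\langle-i\psi'-R\psi,\psi\rangle\dd t
=2\pi\sum_{m\in\Z}\big\langle(m-R)\psi_m,\psi_m\big\rangle.
\]
The spectrum of $R$ lies in $\left]-1,0\right]$. Hence $m-R$ is positive semi-definite for $m\ge0$ and
negative definite for $m<0$.
\end{proof}

\begin{prop}\label{thm:index}
Let $G:\Circ\to\mathrm{GL}(n,\C)$ be smooth, with $\wind G=0$.
\begin{itemize}
\item[(a)] There is a space of smooth elements of $\Hh_+$, of dimension at least $\mu(H)$, whose nonzero
elements satisfy $Q_H(G\psi)<0$.
\item[(b)] Let $\Nn$ be a finite dimensional vector space and let $\sigma:\Nn\to C^\infty(\Circ,\C^n)$ be
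linear. Assume that $Q_H(G\psi+\sigma u)<0$ for every pair $(\psi,u)\ne(0,0)$ with
$\psi\in\Hh_-\oplus\C^n$ smooth and $u\in\Nn$. Then $\dim\Nn\le\mu(H)-n$.
\end{itemize}
\end{prop}
\begin{proof}
Take $g$ as in Lemma~\ref{thm:floquet} and set $\Phi=g^{-1}G$, so that $\wind\Phi=-\mu(H)$.

By (T2), the kernel of $P_+\Phi:\Hh_+\to\Hh_+$ has dimension at least $\mu(H)$. If $\psi\ne0$ is in this
kernel, then $\Phi\psi=P_-\Phi P_+\psi$ is a nonzero element of $\Hh_-$, and it is smooth by (T1). Thus
$\psi$ is smooth and $Q_H(G\psi)=Q_H(g\Phi\psi)<0$. This proves (a).

For (b), consider the operator:
\[
(\Hh_-\oplus\C^n)\oplus\Nn\longrightarrow\Hh_-,\qquad
(\psi,u)\longmapsto P_-\big(\Phi\psi+g^{-1}\sigma u\big).
\]
By (T2), it is Fredholm of index $-\mu(H)+n+\dim\Nn$. It suffices to show that it is injective. Let
$(\psi,u)$ be in its kernel. Then $P_-\Phi\psi=-P_-(g^{-1}\sigma u)$ is smooth, and $P_+\Phi\psi$ is smooth
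by (T1), so $\psi$ is smooth. Moreover $g^{-1}(G\psi+\sigma u)\in\Hh_+$, whence
$Q_H(G\psi+\sigma u)\ge0$. The assumption forces $(\psi,u)=(0,0)$.
\end{proof}

Proposition~\ref{thm:index} is an elementary substitute, on the disk, for the index theorem of Atiyah,
Patodi and Singer \cite{APS}.

\section{Comparison results for Dirichlet and Neumann eigenvalues}\label{sec:comparison}

\subsection{Planar domains and Lagrangian paths}\label{sub:paths}
Fix $B>0$ and an integer $n\ge1$. Let $e_1,\dots,e_n$ be the standard basis of $\C^n$, and let $E$ be the
orthogonal projection onto $\C e_1$. Define a nilpotent matrix $T$ by:
\[
Te_j=c_je_{j+1}\quad(1\le j<n),\qquad Te_n=0,\qquad c_j=\sqrt{B(n-j)/2}.
\]
This is a truncation of the ladder operator of the harmonic oscillator. On functions $s=(s_1,\dots,s_n)$
with values in $\C^n$, consider the operators:
\[
D=\partial_B+T,\qquad\bar D=\bar\partial_B-T^*.
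\]
They are the two components of a unitary connection, that is, pointwise:
\begin{equation}\label{eq:unitary}
\partial\langle s,s'\rangle=\langle Ds,s'\rangle+\langle s,\bar Ds'\rangle,\qquad
\bar\partial\langle s,s'\rangle=\langle\bar Ds,s'\rangle+\langle s,Ds'\rangle.
\end{equation}
Since $T^*T-TT^*=\frac B2\diag(n-1,-1,\dots,-1)$, the first identity in \eqref{eq:scalar} gives:
\begin{equation}\label{eq:curvature}
[D,\bar D]=\tfrac B2I+T^*T-TT^*=\tfrac{nB}2E.
\end{equation}
So the curvature of $n$ copies of the field $B$ has been moved entirely to the first component. On the
other hand, the first component of $D$ does not involve $T$:
\begin{equation}\label{eq:components}
(Ds)_1=\partial_Bs_1,\qquad(\bar Ds)_j=\bar\partial_Bs_j-c_js_{j+1}\quad(1\le j<n).
\end{equation}
The matrices
\[
G_+(z)=e^{-B|z|^2/4}\,e^{\bar zT^*},\qquad G_-(z)=e^{B|z|^2/4}\,e^{-zT}
\]
have positive determinant, because $T$ is nilpotent. Differentiation shows that, for every smooth
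$\C^n$-valued function $F$:
\begin{equation}\label{eq:frames}
\bar D(G_+F)=G_+\bar\partial F,\qquad D(G_-F)=G_-\partial F.
\end{equation}

For the rest of this subsection, $\Omega$ is a smooth simply connected domain. We parametrize its boundary
by $\gamma(t)=f(e^{it})$, where $f:\Disk\to\Omega$ is conformal. Every smooth $\psi\in\Hh_+$ can be written
as $F_\psi\circ\gamma$, where $F_\psi\in C^\infty(\overline\Omega,\C^n)$ is holomorphic in $\Omega$ and
depends linearly on $\psi$. The same holds for smooth $\psi\in\Hh_-\oplus\C^n$, with $F_\psi$
antiholomorphic.

Define on $\Circ$ a real function $h$ and Hermitian matrices $K$ and $H$ by:
\[
h=\tfrac B2\operatorname{Im}(\bar\gamma\gamma'),\qquad
K=i\big(\gamma'T-\bar\gamma'T^*\big),\qquad H=hI+K.
\]
With $W=\diag(2^{-1/2},1,\dots,1)$, define also:
\[
\widetilde H=hI+W^{-1}KW^{-1}.
\]
The systems $H$ and $\widetilde H$ generate the two Lagrangian paths mentioned in the Introduction. The
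matrices $K$ and $W^{-1}KW^{-1}$ have zero diagonal, and
$\int_0^{2\pi}\operatorname{Im}(\bar\gamma\gamma')\dd t=2|\Omega|$. Therefore \eqref{eq:estimate} yields:
\begin{equation}\label{eq:flux}
\mu(H)-n<\frac{nB|\Omega|}{2\pi}\le\mu(\widetilde H).
\end{equation}
Since $W^2=I-\frac12E$, the two quadratic forms are related by:
\begin{equation}\label{eq:twoforms}
Q_{\widetilde H}(W\varphi)=Q_H(\varphi)-\tfrac12Q_h(\varphi_1),
\end{equation}
where $Q_h$ is the form of the scalar system $h$.

\begin{lem}\label{thm:green}
For all $s\in C^\infty(\overline\Omega,\C^n)$ and $v\in C^\infty(\overline\Omega)$:
\begin{align}
Q_H(s\circ\gamma)&=2\|Ds\|^2-2\|\bar Ds\|^2-nB\|s_1\|^2,\label{eq:green}\\
Q_h(v\circ\gamma)&=2\|\partial_Bv\|^2-2\|\bar\partial_Bv\|^2-B\|v\|^2.\label{eq:greenscalar}
\end{align}
\end{lem}
\begin{proof}
Consider the $1$-form $\alpha=\langle Ds,s\rangle\dd z+\langle\bar Ds,s\rangle\dd\bar z$, and set
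$\varphi=s\circ\gamma$. Along $\gamma$ we have:
\[
-i\big(\gamma'Ds+\bar\gamma'\bar Ds\big)=-i\varphi'-H\varphi,
\]
so that $Q_H(\varphi)=-i\int_{\partial\Omega}\alpha$. By \eqref{eq:unitary} and \eqref{eq:curvature}:
\[
\mathrm d\alpha=\big(\partial\langle\bar Ds,s\rangle-\bar\partial\langle Ds,s\rangle\big)\dd z\wedge\mathrm d\bar z
=\big(\tfrac{nB}2|s_1|^2+|\bar Ds|^2-|Ds|^2\big)\dd z\wedge\mathrm d\bar z.
\]
As $\mathrm dz\wedge\mathrm d\bar z=-2i\dd x\wedge\mathrm dy$, Stokes' theorem gives \eqref{eq:green}.
Formula \eqref{eq:greenscalar} is the case $n=1$.
\end{proof}

\subsection{Comparison results}\label{sub:results}
We begin with the magnetic inequalities. Each Landau level has $B/2\pi$ states per unit area, so both
statements compare $\Omega$ with the first $n$ levels of the plane.

\begin{prop}\label{thm:dirichlet}
Let $\Omega$ be a simply connected domain of finite area. For all $B>0$ and all integers $n\ge1$:
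\[
N^D_B\big((2n+1)B\big)<\frac{nB|\Omega|}{2\pi}.
\]
\end{prop}
\begin{proof}
Let $\Nn\subset C_c^\infty(\Omega)$ be a finite dimensional space whose nonzero elements satisfy
$\|\nabla_Bu\|^2<(2n+1)B\|u\|^2$. We must show that $\dim\Nn<nB|\Omega|/2\pi$. All the supports lie in one
of the domains \eqref{eq:exhaustion}, so we may assume that $\Omega$ is smooth.

For $u\in\Nn$ the left side of \eqref{eq:greenscalar} vanishes. Together with \eqref{eq:scalar}, this gives
$\|\nabla_Bu\|^2=4\|\bar\partial_Bu\|^2+B\|u\|^2$. Hence:
\begin{equation}\label{eq:small}
2\|\bar\partial_Bu\|^2<nB\|u\|^2,\qquad u\in\Nn\setminus\{0\}.
\end{equation}
The function $1/(\pi\bar z)$ is a fundamental solution of $\partial$. By \eqref{eq:frames}, the convolution
formula
\[
S_u=G_-\Big(\frac1{\pi\bar z}*\big(u\,G_-^{-1}e_1\big)\Big)
\]
defines a solution of $DS_u=ue_1$, which is smooth on $\C$ and linear in $u$. Given $u\in\Nn$ and a smooth
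$\psi\in\Hh_-\oplus\C^n$, not both zero, set $s=G_-F_\psi+S_u$. Then $Ds=ue_1$, and \eqref{eq:green} becomes:
\begin{equation}\label{eq:Qdirichlet}
Q_H(s\circ\gamma)=2\|u\|^2-2\|\bar Ds\|^2-nB\|s_1\|^2.
\end{equation}
We claim that this number is negative.

Suppose that $u\ne0$. By \eqref{eq:components} we have $\partial_Bs_1=u$. Since $u$ has compact support, we
can integrate by parts:
\[
\|u\|^2=\int_\Omega(\partial_Bs_1)\,\bar u=-\int_\Omega s_1\,\overline{\bar\partial_Bu}
\le\|s_1\|\,\|\bar\partial_Bu\|.
\]
In particular $s_1\neq0$, and \eqref{eq:small} gives $2\|u\|^2<nB\|s_1\|^2$. So \eqref{eq:Qdirichlet} is negative.

Suppose that $u=0$. Then $s\ne0$, and \eqref{eq:Qdirichlet} is negative unless $s_1=0$ and $\bar Ds=0$. In
that case \eqref{eq:components} would give successively $s_2=0,\dots,s_n=0$, because $c_j\ne0$ for $j<n$. This
proves the claim.

We can now apply Proposition~\ref{thm:index}(b) with $G=G_-\circ\gamma$ and $\sigma u=S_u\circ\gamma$. Using
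\eqref{eq:flux}, we get $\dim\Nn\le\mu(H)-n<nB|\Omega|/2\pi$.
\end{proof}

\begin{prop}\label{thm:neumann}
Let $\Omega$ be a smooth simply connected domain. For all $B>0$ and all integers $n\ge1$:
\[
N^N_B\big((2n-1)B\big)\ge\frac{nB|\Omega|}{2\pi}.
\]
\end{prop}
\begin{proof}
Apply Proposition~\ref{thm:index}(a) to $\widetilde H$ and $G=W(G_+\circ\gamma)$, and let $\mathcal M\subset\Hh_+$
be the resulting space. By \eqref{eq:flux}, $\dim\mathcal M\ge nB|\Omega|/2\pi$.

Given $\psi\in\mathcal M\setminus\{0\}$, set $s=G_+F_\psi$ and $v=s_1$. Then $\bar Ds=0$ by \eqref{eq:frames}, and
$\|Ds\|\ge\|\partial_Bv\|$ by \eqref{eq:components}. Using \eqref{eq:twoforms}, Lemma~\ref{thm:green} and
\eqref{eq:scalar}, we obtain:
\begin{align*}
0>Q_{\widetilde H}(G\psi)
&=2\|Ds\|^2-nB\|v\|^2-\|\partial_Bv\|^2+\|\bar\partial_Bv\|^2+\tfrac B2\|v\|^2\\
&\ge\|\partial_Bv\|^2+\|\bar\partial_Bv\|^2-\big(n-\tfrac12\big)B\|v\|^2\\
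&=\tfrac12\big(\|\nabla_Bv\|^2-(2n-1)B\|v\|^2\big).
\end{align*}
In particular $v\ne0$. So the linear map $\psi\mapsto v$ is injective on $\mathcal M$, and its image is
admissible in the definition of $N^N_B\big((2n-1)B\big)$.
\end{proof}

Neumann eigenvalues can behave badly under approximation of the domain from inside. For the conformal
exhaustion, however, they are semicontinuous in the direction that we need.

\begin{lem}\label{thm:semicontinuity}
Let $\Omega$ be a simply connected domain of finite area, and let $\Omega_r$ be as in \eqref{eq:exhaustion}.
For all $k\ge1$:
\[
\nu_{k+1}(\Omega)\le\liminf_{r\to1}\nu_{k+1}(\Omega_r).
\]
\end{lem}
\begin{proof}
We may assume that $\nu_{k+1}(\Omega)>0$. Fix $0<c<c'<\nu_{k+1}(\Omega)$. The spectral projection of the
Neumann Laplacian for the interval $[0,c']$ has rank at most $k$. Hence there are
$\chi_1,\dots,\chi_k\in L^2(\Omega)$ such that:
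\[
c'\|u\|^2\le\|\nabla u\|^2+\sum_{j=1}^k\Big|\int_\Omega u\chi_j\Big|^2,\qquad u\in H^1(\Omega).
\]
After replacing $c'$ by $c$, we may take the $\chi_j$ continuous and compactly supported in $\Omega$.

Set $\rho=|f'|^2$ and $\xi_j=\rho\cdot(\chi_j\circ f)\in C_c(\Disk)$. Let $v\in C^\infty(\overline\Disk)$ and
$\theta\in\R$. The function $u$ defined by $u\big(f(e^{i\theta}\zeta)\big)=v(\zeta)$ is bounded and has the same
Dirichlet integral as $v$, so it belongs to $H^1(\Omega)$. Therefore:
\begin{equation}\label{eq:rotated}
c\int_\Disk\rho(e^{i\theta}\zeta)|v(\zeta)|^2\le\int_\Disk|\nabla v|^2
+\sum_{j=1}^k\Big|\int_\Disk v(\zeta)\xi_j(e^{i\theta}\zeta)\Big|^2.
\end{equation}
Let $p_r(\theta)\dd\theta$ be the Poisson probability measure of the point $r\in\Disk$. Let
$\rho_r(\zeta)=r^2\rho(r\zeta)$ be the Jacobian of the map $\zeta\mapsto f(r\zeta)$. For fixed $\zeta\in\Disk$, the
function $\eta\mapsto\rho(\eta\zeta)$ is subharmonic near $\overline\Disk$, so:
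\[
\rho_r(\zeta)\le\rho(r\zeta)\le\int_{-\pi}^{\pi}\rho(e^{i\theta}\zeta)\,p_r(\theta)\dd\theta.
\]
Assume now that $\int_\Disk v\xi_j=0$ for all $j$. We integrate \eqref{eq:rotated} against $p_r$, and apply the
Cauchy--Schwarz inequality to the last term. This gives:
\[
(c-\varepsilon_r)\int_\Disk\rho_r|v|^2\le\int_\Disk|\nabla v|^2,\qquad
\varepsilon_r=\sum_{j=1}^k\int_{-\pi}^\pi p_r(\theta)
\int_\Disk\frac{|\xi_j(e^{i\theta}\zeta)-\xi_j(\zeta)|^2}{\rho_r(\zeta)}\,\dd\theta.
\]
On each compact subset of $\Disk$, the functions $\rho_r$ with $r\ge\frac12$ have a common positive lower bound.
Also, $p_r$ concentrates at $\theta=0$ as $r\to1$. Hence $\varepsilon_r\to0$.

The last inequality holds on a subspace of $C^\infty(\overline\Disk)$ of codimension at most $k$. Transplant it to
$\Omega_r$ by $\zeta\mapsto f(r\zeta)$. Since $C^\infty(\overline{\Omega_r})$ is dense in $H^1(\Omega_r)$, we get
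$\nu_{k+1}(\Omega_r)\ge c-\varepsilon_r$. Now let $r\to1$, and then $c\to\nu_{k+1}(\Omega)$.
\end{proof}

It remains to let the field tend to zero while the number of Landau levels tends to infinity.

\begin{teo}\label{thm:main}
Let $\Omega\subset\R^2$ be a simply connected domain of finite area. Then, for all $k\ge1$:
\[
\nu_{k+1}(\Omega)\le\frac{4\pi k}{|\Omega|}\le\lambda_k(\Omega).
\]
\end{teo}
\begin{proof}
Given $\lambda>0$ and $n\ge1$, set $B=\lambda/(2n)$, so that:
\[
\frac{nB|\Omega|}{2\pi}=\frac{\lambda|\Omega|}{4\pi},\qquad(2n-1)B<\lambda<(2n+1)B.
\]
If $u$ vanishes for $|z|>M$, then \eqref{eq:scalar} gives:
\begin{equation}\label{eq:weakfield}
\big|\,\|\nabla_Bu\|-\|\nabla u\|\,\big|\le\frac{\lambda M}{4n}\|u\|.
\end{equation}

Let $\lambda>\lambda_k(\Omega)$. There are $\lambda'<\lambda$ and a $k$-dimensional space
$\Nn\subset C^\infty_c(\Omega)$ on which $\|\nabla u\|^2\le\lambda'\|u\|^2$. By \eqref{eq:weakfield}, for $n$ large
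the nonzero elements of $\Nn$ satisfy $\|\nabla_Bu\|^2<\lambda\|u\|^2$. Proposition~\ref{thm:dirichlet} then gives
$k<\lambda|\Omega|/4\pi$. Letting $\lambda$ decrease to $\lambda_k(\Omega)$ proves the Dirichlet inequality.

For the Neumann inequality, assume first that $\Omega$ is smooth and contained in $\{|z|\le M\}$. Let
$\lambda>4\pi k/|\Omega|$. By Proposition~\ref{thm:neumann}, for each $n$ there is a subspace of $H^1(\Omega)$ of
dimension $k+1$ on which $\|\nabla_Bv\|^2\le\lambda\|v\|^2$. By \eqref{eq:weakfield}:
\[
\sqrt{\nu_{k+1}(\Omega)}\le\sqrt\lambda+\frac{\lambda M}{4n}.
\]
Let $n\to\infty$, and then $\lambda\to4\pi k/|\Omega|$. For general $\Omega$, apply the smooth case to $\Omega_r$,
and use Lemma~\ref{thm:semicontinuity} together with $|\Omega_r|\to|\Omega|$.
\end{proof}

In terms of counting functions, Theorem~\ref{thm:main} says that
$N^D_0(\lambda)\le\lambda|\Omega|/4\pi\le N_0^N(\lambda)$ for all $\lambda>0$. Laptev's argument for products
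\cite{Lap} now gives the conjecture for a class of domains in every dimension. We denote by $\omega_d$ the volume
of the unit ball of $\R^d$.

\begin{cor}
Let $d\ge3$, and let $\Omega\subset\R^2$ and $\Omega'\subset\R^{d-2}$ be bounded Lipschitz domains, with $\Omega$
simply connected. For all $\lambda>0$, the counting functions of $\Omega\times\Omega'$ satisfy:
\[
N^D_0(\lambda)\le(2\pi)^{-d}\omega_d\,|\Omega\times\Omega'|\,\lambda^{d/2}\le N^N_0(\lambda).
\]
\end{cor}
\begin{proof}
By separation of variables and Theorem~\ref{thm:main}:
\[
N_0^D(\lambda)\le\frac{|\Omega|}{4\pi}\sum_j\big(\lambda-\lambda_j(\Omega')\big)_+,\qquad
N_0^N(\lambda)\ge\frac{|\Omega|}{4\pi}\sum_j\big(\lambda-\nu_j(\Omega')\big)_+.
\]
The inequalities of Berezin and Kr\"oger (see \cite{Ber,Kro,Lap}) state that:
\[
\sum_j\big(\lambda-\lambda_j(\Omega')\big)_+\le
\frac{|\Omega'|}{(2\pi)^{d-2}}\int_{\R^{d-2}}\big(\lambda-|p|^2\big)_+\dd p
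\le\sum_j\big(\lambda-\nu_j(\Omega')\big)_+.
\]
Finally, $\pi\int_{\R^{d-2}}(\lambda-|p|^2)_+\dd p=\omega_d\lambda^{d/2}$ by Fubini's theorem.
\end{proof}

\section{Final remarks and conjectures}\label{sec:final}

By Weyl's law, the constant $4\pi$ in Theorem~\ref{thm:main} is optimal for each fixed bounded Lipschitz domain.
In a magnetic field the estimate can be sharp already for the first eigenvalue. On the disk centered at the
origin with flux $B|\Omega|/2\pi=1$, the function $\big(1-\frac B2|z|^2\big)e^{-B|z|^2/4}$ is a Dirichlet
eigenfunction with eigenvalue $3B$. Thus $N^D_B(3B)\ge1$ on every larger disk, while
Proposition~\ref{thm:dirichlet} says that $N^D_B(3B)=0$ on every simply connected domain of flux at most $1$.

By domain monotonicity, a domain $\Omega$ contained in a simply connected domain $\widehat\Omega$ satisfies
$\lambda_k(\Omega)\ge4\pi k/|\widehat\Omega|$. This improves on the bound $2\pi k/|\Omega|$ of \cite{Ber,LY} as soon
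as $|\widehat\Omega|<2|\Omega|$, but it falls short of \eqref{eq:polya} when the holes have positive area. Simple
connectivity entered our proof when we identified the boundary values of holomorphic functions with $\Hh_+$. It
cannot be removed by an argument that uses only the flatness of the metric. Indeed, the flat cylinder
$(\R/\ell\Z)\times\left]0,1\right[$ has area $\ell$ and first Dirichlet eigenvalue $\pi^2$, which is less than
$4\pi/\ell$ for $\ell<4/\pi$.

We conjecture that Propositions~\ref{thm:dirichlet} and \ref{thm:neumann} hold for all smooth planar domains; in
the Dirichlet case this is, in essence, the magnetic form of P\'olya's inequality considered in \cite{FLW}. By the
proof of Theorem~\ref{thm:main}, it would imply \eqref{eq:polya} for all smooth domains with holes.

\end{document}
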